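\documentclass[11pt]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{fullpage}

\newtheorem{theorem}{Theorem}
\newtheorem{example}[theorem]{Example}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{thmx}{Theorem}
\renewcommand{\thethmx}{\Alph{thmx}}

\newcommand{\E}{\mathbb{E}}
\renewcommand{\P}{\mathbb{P}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\Opt}{\mathsf{Opt}}
\newcommand{\Base}{\mathsf{Base}}
\newcommand{\Mid}{\mathsf{Middle}}
\newcommand{\Thin}{\mathsf{Thin}}
\newcommand{\Res}{\mathsf{Reserve}}
\newcommand{\Mix}{\mathsf{Mix}}
\newcommand{\Poly}{\mathcal{P}}
\newcommand{\X}{\mathcal{X}}
\newcommand{\bt}{\bar t}
\newcommand{\bM}{\bar M}
\newcommand{\bE}{\bar E}
\newcommand{\Um}{U_{\mathrm{mid}}}
\newcommand{\Ur}{U_{\mathrm{rare}}}
\DeclareMathOperator{\spn}{span}
\newcommand{\bspn}{\overline{\operatorname{span}}}
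\allowdisplaybreaks

\title{Matroid Philosophers Beyond One Half}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
The elements of a matroid arrive in a known order with independent random values, and we must select an independent set online. The matroid prophet inequality gives an efficient policy that earns half as much as the optimal online policy. Can an efficient policy do better?

We show that it can. There is an absolute constant $\delta>0$ and a randomized polynomial-time policy that earns a $1/2+\delta$ fraction of the optimal online value for every matroid, given by an independence oracle, and every arrival order.

The proof rests on a linear program that is valid for online policies but not for the prophet. It extends to matroids the constraint that a stopping rule can only spend the probability it has left. The constraints concern pairs of elements that become parallel after a small contraction. We solve the program against sampled constraints and turn its solution into a policy using posted prices.
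\end{abstract}

\section{Introduction}

Bayesian online selection is a basic model of sequential allocation. Elements $1,\dots,n$ arrive in order, and each reveals a value drawn independently from a known distribution. Each must be accepted or rejected at once, and the accepted elements must be independent in a matroid.

The classical benchmark is a prophet who sees all values in advance. Kleinberg and Weinberg~\cite{KW} showed how to earn half of the prophet's value in every matroid, which is best possible already in rank one.

A decision maker, however, may care more about the best \emph{online} policy. Backward induction finds this policy in exponential time, and efficient approximations to it are known as \emph{philosopher inequalities}. For bipartite matching, Papadimitriou et al.~\cite{PPSW} showed that this benchmark admits a ratio above $1/2$. For matroids there are approximation schemes in special laminar cases~\cite{ANSS,DP}, while for graphic matroids some constant ratio is PSPACE-hard to achieve~\cite{DP}. To our knowledge, the best guarantee for general matroids, and even for graphic ones, has remained the $1/2$ inherited from the prophet inequality. In this work we ask whether that barrier is real.

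\subsection{Our Contribution}

We show that it is not.

\begin{thmx}[Restatement of Theorem~\ref{thm:main}]
There is an absolute constant $\delta>0$ and a randomized polynomial-time policy whose expected value is at least $1/2+\delta$ times that of the optimal online policy, for every matroid, every known arrival order, and all independent nonnegative values with explicitly given finite supports.
\end{thmx}

Our $\delta$ is extremely small. The theorem decides whether $1/2$ can be beaten, and leaves the best ratio open.

\paragraph{Setup}
We start from prices that certify a number $T$: a simple policy earns $T$, and no policy earns more than $2T$. The difficult instances are therefore those where the optimal online policy earns almost $2T$. On these instances we have to earn noticeably more than $T$, without knowing how the optimal policy does it.

\paragraph{Techniques}
Our starting point is the LP method of D\"utting, Lattanzi, Paes Leme and Vassilvitskii~\cite{DLPV} for secretaries with advice. They describe a policy by its conditional acceptance probabilities $z(i,s)$. Their Non-Filtering property says that conditioning on a later signal does not change the law of what the policy knew earlier. This makes the probability left for a later candidate linear in $z$:
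\begin{equation}\label{eq:source}
z(i,s)\le 1-\sum_{j<i}\sum_{s'}z(j,s')\,c(i,s,j,s'),
\end{equation}
with coefficients that do not depend on the policy. They then convert LP solutions back into policies.

In a matroid, \eqref{eq:source} applies only within parallel classes, and there may be no parallel elements at all. We instead consider pairs $(f,j)$, where $j$ is a rare large value that arrives after $f$ and becomes parallel to $f$ once a small set is contracted. If an online policy accepts $f$ with probability $x_f$ and $j$ appears with probability $p_j$, then both events occur with probability $x_fp_j$. A policy that earns almost $2T$ has to accept both members of almost all such pairs, so these pairs cannot crowd into a set of small rank. This gives a family of linear constraints on $x$ (Proposition~\ref{prop:valid}), which we can satisfy on average by sampling (Proposition~\ref{prop:solve}).

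In the other direction, we turn a solution $x$ into two policies. If $x$ forms few pairs, then accepting a thin sample from $x$ blocks less value than it earns (Proposition~\ref{prop:thin}). If it forms many pairs, posted prices reserve room for a constant fraction of their value (Proposition~\ref{prop:reserve}). A third policy handles values that are moderately above their price (Proposition~\ref{prop:middle}).

\subsection{Related Work}

\paragraph{Approximating the Optimal Online Policy}
Anari et al.~\cite{ANSS} gave an approximation scheme for laminar matroids of constant depth. DeHaan and Pashkovich~\cite{DP}, whose work is closest to ours, gave one for laminar matroids with left-to-right arrivals and proved the hardness result above. For matching, the ratio $0.51$ of~\cite{PPSW} was raised to $1-1/e$~\cite{BDM} and later to $0.678$~\cite{BDPSW}. Sun, Tang and Wang~\cite{STW} beat $1/2$ for matching with an unknown order. They exploit the fact that nearly tight instances split into an almost deterministic part and a rare, valuable part. Our split into ordinary and rare values follows the same idea.

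\paragraph{Matroid Prophet Inequalities}
The ratio $1/2$ also holds against the ex-ante relaxation~\cite{LS}. Restricting a policy to a direct sum of minors appears in~\cite{FSZ}, and static prices of this kind are used in~\cite{KP,MNV}. Lemma~\ref{lem:prices} is a version of these constructions, and we claim no novelty for it. Section~\ref{sec:reserve} builds on the expected critical values and the revenue--utility accounting of~\cite{KW}. Example~\ref{ex:pairs} is modeled on the high-girth instances of Alon et al.~\cite{AGP}. In \emph{random} order, a ratio of $1-1/e$~\cite{EHKS}, and slightly more~\cite{EH}, is possible even against the prophet. Those results do not apply to a fixed order.

\paragraph{LPs for Online Policies}
The formulation of~\cite{DLPV} generalizes the secretary LP of Buchbinder, Jain and Singh~\cite{BJS}. A constraint like \eqref{eq:source} for each offline vertex also underlies the matching results~\cite{PPSW,BDM,BDPSW}.

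\section{Model of Online Selection in a Matroid}\label{sec:model}

A matroid $M$ on $[n]$ is given by an independence oracle, and its elements arrive in the order $1,\dots,n$. Their values are independent and nonnegative, with finite distributions given by rational numbers. We delete loops and elements whose value is always zero.

A \emph{type} $i$ is an element $e(i)$ together with a possible value $v_i$. It is \emph{realized} with probability $p_i>0$. We regard the types of an element as parallel copies of it, and write $f\prec j$ if $e(f)<e(j)$. We write $r$ for the rank function, $r(X\mid Y)=r(X\cup Y)-r(Y)$, and $a(X)=\sum_{i\in X}a_i$. The polytope $\Poly(M)$ consists of the marginal vectors of random independent sets of types.

Fix an optimal online policy. Let $I$ be the set of types it accepts, let $x^*_i=\P[i\in I]$, and let $\Opt=\E\,v(I)$. We use the name of a policy also for its expected value.

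\begin{example}[Hidden parallel pairs]\label{ex:pairs}
In $\mathbb R^{m+d}$, let $f_1,\dots,f_m$ be the first $m$ unit vectors. Let $j_a=f_a+g_a$, where the $g_a$ are generic in the last $d\ge1$ coordinates. The $f_a$ arrive first and have value $1$. Each $j_a$ has value $1/q$ with probability $q$, and $0$ otherwise.

No two elements are parallel, and the prophet earns at least $(2-q)m$. An online policy earns at most $m+d/q$, which is about $m$ if $d\ll qm$. If instead $1\ll qm\ll d\ll m$, then $\Opt$ is about $2m$. So a subspace of negligible dimension can change $\Opt$ by a factor of two.
\end{example}

\subsection{Prices}

Given prices $t_e$, put $t_i=t_{e(i)}$ and $E_\theta=\{i:t_i>\theta\}$. The \emph{surplus} of type $i$ is $u_i=p_i(v_i-t_i)^+$. Let $M^*$ be the direct sum, over the distinct prices $\theta$, of the restrictions of $M/E_\theta$ to the types of price $\theta$.

\begin{lemma}\label{lem:prices}
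There are positive prices for which $(u_i/t_i)_i$ lies in the base polytope of $M^*$. For these prices,
\[
T:=\sum_i u_i=\int_0^\infty r(E_\theta)\,d\theta
\]
is the maximum $t$-weight of an independent set of $M$. The policy $\Base$, which accepts $i$ if $v_i\ge t_i$ and independence in $M^*$ is preserved, earns at least $T$.
\end{lemma}

\begin{proof}
For a set $X$ of elements let $U_X(\theta)=\sum_{e(i)\in X}p_i(v_i-\theta)^+$. Take the largest $\theta$ such that $U_X(\theta)\ge\theta r(X)$ for some nonempty $X$. Then $\theta>0$, and $U_X(\theta)\le\theta r(X)$ for all $X$. Tight sets are closed under union, and the maximal one is a flat. Give it price $\theta$, contract it, and repeat. By maximality the next price is smaller. This proves the first claim, and summing over the minors gives the formula for $T$.

Let $A$ be the output of $\Base$, and let $W$ be the set of types already spanned in $M^*$ when their element arrives. Then $u(W)\le t(A)$. Since the event $i\in W$ is independent of the value of $e(i)$, we get $\Base=\E[t(A)+T-u(W)]\ge T$.
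\end{proof}

Writing $v_i=t_i+(v_i-t_i)^+-(t_i-v_i)^+$ gives
\begin{equation}\label{eq:delta}
\Delta:=2T-\Opt=\E[T-t(I)]+\sum_i(p_i-x_i^*)(v_i-t_i)^++\sum_i x^*_i(t_i-v_i)^+ .
\end{equation}
All three terms are nonnegative. Our goal is to earn $T-\Delta/2$ plus a constant fraction of $T$.

\subsection{Bands and Kinds of Types}

Let $\lambda$ be a sufficiently small absolute constant with $1/\lambda$ an integer, and put
\[
\alpha=\lambda^2,\qquad \beta=\lambda^3,\qquad K=\lambda^{-4},\qquad k=\lambda^{-8},\qquad \varepsilon=\lambda^{12}.
\]
Constants hidden in $O(\cdot)$ depend on neither $\lambda$ nor the instance.

A type is \emph{rare} if $v_i>Kt_i$, and \emph{ordinary} if $(1-\varepsilon)t_i\le v_i\le Kt_i$. An ordinary type is \emph{middle} if $v_i>(1+\varepsilon)t_i$. The letter $f$ always denotes an ordinary type, and $j$ a rare type. Let $\Um$ and $\Ur$ be the total surplus of the middle and rare types. From all other types the optimal policy collects surplus at most $\varepsilon T$ and misses at most $\Delta$. Hence
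\begin{equation}\label{eq:surplus}
\Um+\Ur\ge T-\varepsilon T-\Delta .
\end{equation}

Draw a shift $s\in[0,1)$ uniformly, and let $\theta_\ell=(1+\varepsilon)^{\ell+s}$ for $\ell\in\mathbb Z$. The \emph{bands} are $B_\ell=\{i:\theta_{\ell-1}<t_i\le\theta_\ell\}$, and $B_{>\ell}=E_{\theta_\ell}$. Let $\bt_i$ be the largest price in the band of $i$, so that $t_i\le\bt_i\le(1+\varepsilon)t_i$. Define
\[
\bM=\bigoplus_\ell\,(M/B_{>\ell})|B_\ell .
\]
Independence in $M^*$ implies independence in $\bM$, which implies independence in $M$. In particular $u/\bt\in\Poly(\bM)$.

Let $\bspn$ denote span in $\bM$, and let $\rho(Y)$ be the $\bt$-weight of any basis of $Y$ in $\bM$. The function $\rho$ is monotone and submodular, and its maximum $\bar T$ is at most $(1+\varepsilon)T\le2T$. Summing rank constraints over the bands gives, for every set $Y$ and every $y\in\Poly(\bM)$,
\begin{equation}\label{eq:span}
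\sum_{i\in\bspn(Y)}\bt_iy_i\le\rho(Y)\le\bt(Y),\qquad\text{and so}\qquad u(\bspn(Y))\le\bt(Y).
\end{equation}
Every rare type satisfies
\begin{equation}\label{eq:rare}
p_j\bt_j\le 2u_j/K\qquad\text{and}\qquad u_j\le p_jv_j\le\tfrac32u_j .
\end{equation}

Finally, let $\bar I\subseteq I$ be obtained by scanning $I$ in arrival order and keeping each type that preserves independence in $\bM$. For a fixed shift put $D=\Delta/\varepsilon+\E\,\bt(I\setminus\bar I)$.

\begin{lemma}\label{lem:shift}
$\E_s[D]\le3\Delta/\varepsilon$.
\end{lemma}

\begin{proof}
Let $\phi(\theta)=r(E_\theta)-|I\cap E_\theta|$, so that $\int_0^\infty\phi=T-t(I)$. Since $I$ is independent, $r(I\cap B_\ell\mid B_{>\ell})\ge|I\cap B_\ell|-\phi(\theta_\ell)$. Thus $\bt(I\setminus\bar I)\le\sum_\ell\theta_\ell\phi(\theta_\ell)$. The average of this sum over $s$ is $(T-t(I))/\ln(1+\varepsilon)\le2(T-t(I))/\varepsilon$. Now use \eqref{eq:delta}.
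\end{proof}

The shift is fixed until Section~\ref{sec:main}.

\section{Partners and LP Formulation}\label{sec:lp}

Our variables are the acceptance probabilities of the ordinary types. They range over the polymatroid
\[
\X=\{x\in\Poly(\bM):\ x\le p,\ x\text{ is supported on ordinary types}\}.
\]
To state the remaining constraints we need two notions.

\paragraph{Partners}
Let $S$ be a set of types. Let $C_S^0(f)$ be the set of rare types $j\succ f$ such that $f$ and $j$ are parallel non-loops in $\bM/S$. Such types lie in the band of $f$. Call $f$ \emph{heavy} if $u(C^0_S(f))>2\bt_f$. The set of \emph{partners} of $f$ is $C(f)=\emptyset$ if $f$ is heavy, and $C(f)=C^0_S(f)$ otherwise. Put $w_f=w_f(S)=\sum_{j\in C(f)}p_jv_j$. By \eqref{eq:rare},
\begin{equation}\label{eq:partner}
u(C(f))\le w_f\le3\bt_f\qquad\text{and}\qquad p(C(f))\le4/K .
\end{equation}

\paragraph{Tokens}
A \emph{token} is a type with a positive weight. For a collection $Y$ of tokens, let $Y_\theta$ be the set of types carrying a token of weight above $\theta$. Let $\bE_\theta=\{i:\bt_i>\theta\}$. For a set $A$ of types define, with ranks in the original matroid $M$,
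\[
\Phi(Y;A)=\int_0^\infty r(\bE_\theta\cup Y_\theta\mid A)\,d\theta,\qquad
R(X\mid Y;A)=\int_0^\infty r(X_\theta\mid A\cup\bE_\theta\cup Y_\theta)\,d\theta .
\]
Think of every type $i$ as carrying a \emph{base token} of weight $\bt_i$. Then $\Phi(Y;A)$ is the maximum weight of an independent set in $M/A$ formed from $Y$ and the base tokens, and $R(X\mid Y;A)=\Phi(X\cup Y;A)-\Phi(Y;A)$. We omit $Y$ or $A$ from $R$ when it is empty.

The function $R$ is monotone and submodular in $X$, is nonincreasing in $Y$ and $A$, and is at most the total weight of $X$. Multiplying the weights in $X$ by $\kappa\ge1$ multiplies $R(X;A)$ by at least $\kappa$, because $\bE_{\theta}\subseteq\bE_{\theta/\kappa}$.

\paragraph{The Constraints}
For $j\in C(f)$, the \emph{pair} $[f,j]$ consists of two tokens of weight $v_j/100$, one on $f$ and one on $j$. Given $S$ and a collection $G$ of tokens, define
\[
h_{fj}=2v_j-100\,R([f,j]\mid G)\in[0,2v_j],\qquad
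h_f(S,G)=\sum_{j\in C(f)}p_jh_{fj}\in[0,6\bt_f].
\]
The coefficient $h_{fj}$ measures how far the pair is from fitting next to $G$. As in \eqref{eq:source}, the coefficients do not depend on the policy.

\begin{proposition}\label{prop:valid}
The vector $\bar x_f=\P[f\in\bar I]$ lies in $\X$ and satisfies $\bt\cdot\bar x\ge T-D-2T/K$. Moreover, for every $S$ and $G$,
\begin{equation}\label{eq:cut}
h(S,G)\cdot\bar x\le6\,\bt(S)+100\,R(G)+103\,\Delta+O(\lambda^4)T .
\end{equation}
\end{proposition}

\begin{proof}
Clearly $\bar x\in\X$. A type that is neither ordinary nor rare has $t_i\le(t_i-v_i)/\varepsilon$. So \eqref{eq:delta} and \eqref{eq:rare} show that the ordinary types in $I$ have expected $t$-weight at least $T-\Delta/\varepsilon-2T/K$. Removing $I\setminus\bar I$ gives the bound on $\bt\cdot\bar x$.

Whether $f\in\bar I$ is decided before any partner of $f$ arrives, and is therefore independent of which partners are realized. This is the step that fails for a prophet. It gives
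\[
h(S,G)\cdot\bar x=\E\sum_{f\in\bar I}\ \sum_{j\in C(f)\text{ realized}}h_{fj}.
\]
We remove three groups of terms in turn.
\begin{enumerate}
\item Terms where an earlier member of $\bar I$ is parallel to $f$ in $\bM/S$. This too is decided when $f$ arrives. Since $\bar I$ is independent in $\bM$, these types $f$ have total $\bt$-weight at most $\bt(S)$. They contribute at most $6\bt(S)$.
\item Terms where a second member of $C(f)$ is realized. By \eqref{eq:partner} they contribute at most $\sum_f\bar x_f\cdot2w_f\cdot4/K\le48T/K$.
\item Terms with $j\notin I$. After the first step each $j$ occurs at most once. By \eqref{eq:rare} and \eqref{eq:delta} they contribute at most $2\sum_j(p_j-x^*_j)v_j\le3\Delta$.
\end{enumerate}
The remaining terms form a collection $\Pi$ of disjoint pairs inside the independent set $I$. Use their tokens on these pairs, and base tokens on the rest of $I$. As $\bt_f=\bt_j$ within a pair,
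\[
R(\Pi)\ge\bt(I)-\bar T+\sum_{[f,j]\in\Pi}\Big(\frac{2v_j}{100}-2\bt_j\Big).
\]
By submodularity, $\sum_{\Pi}R([f,j]\mid G)\ge R(\Pi\mid G)\ge R(\Pi)-R(G)$. Hence
\[
\sum_\Pi h_{fj}\le100\Big(R(G)+\bar T-\bt(I)+2\sum_{j\in I}\bt_j\Big).
\]
The right side has expectation at most $100(R(G)+\varepsilon T+\Delta+4T/K)$, which proves \eqref{eq:cut}.
\end{proof}

\paragraph{Solving the LP}
Our policies use only the constraints that $x$ itself is likely to generate. Given $x\in\X$, draw $S$ and then $G$ as follows.
\begin{itemize}
\item Each element independently contributes at most one of its types to $S$. It contributes an ordinary type $f$ with probability $\beta x_f$, and a rare type $j$ with probability $p_j$.
\item Each element $e$ independently contributes at most one pair to $G$. For $e(f)=e$ and $j\in C(f)$, it contributes $[f,j]$ with probability $\alpha x_fp_j$.
\end{itemize}
Write $w(x)=\E\,w(S)$ and $h(x)=\E\,h(S,G)$. Since $\bt\cdot x\le2T$,
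\begin{equation}\label{eq:small}
\E\,\bt(S)\le2\beta T+2T/K\le3\beta T\qquad\text{and}\qquad100\,\E\,R(G)\le12\alpha T .
\end{equation}

\begin{proposition}\label{prop:solve}
In polynomial time one can sample $x\in\X$ such that
\[
\E\big[(\bt-2h(x))\cdot x\big]\ge T-O(\lambda)T-O(D).
\]
\end{proposition}

\begin{proof}
We use the regret bound for gradient ascent with lazy projections~\cite{SS}. Suppose that $\X$ lies in the ball of radius $a$ about $0$, that $\|y^d\|_2\le b$ for all $d$, and that $x^d$ is the Euclidean projection of $\eta\sum_{d'<d}y^{d'}$ onto $\X$. Then
\[
\sum_{d=1}^Ly^d\cdot(x'-x^d)\le\frac{a^2}{2\eta}+\eta b^2L\qquad\text{for all }x'\in\X .
\]
This holds for every sequence, so $y^d$ may depend on $x^d$.

In round $d$, draw $(S^d,G^d)$ from $x^d$, and set $y^d_f=\bt_f-2h_f(S^d,G^d)$. If there are $m$ types, we can take $a=\sqrt m$ and $b=12T\sqrt m$. With $L=O(m^2/\lambda^2)$ and a suitable $\eta$, the average regret is at most $\lambda T$. Proposition~\ref{prop:valid} and \eqref{eq:small} give $\E[y^d\cdot\bar x]\ge T-O(\lambda)T-O(D)$. Also $\E[y^d\cdot x^d]=\E[(\bt-2h(x^d))\cdot x^d]$. Output $x^d$ for a uniformly random $d$.
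\end{proof}

\section{Two Greedy Policies}\label{sec:greedy}

A \emph{greedy policy} activates each realized type independently, with a probability that depends on the type. It accepts every active type that preserves independence in $\bM$. Let $A$ be its output, and let $W$ be the set of types spanned in $\bM$ by earlier active types.

Suppose that only ordinary and rare types are activated, and that the types in a set $Q$ are always activated when realized. Since $(1-\varepsilon)t_i\ge\bt_i-2\varepsilon t_i$ and $t(A)\le T$, the policy earns at least
\begin{equation}\label{eq:greedy}
u(Q)+\E\big[\bt(A)-u(Q\cap W)\big]-2\varepsilon T .
\end{equation}

\paragraph{Middle Types}
The policy $\Mid$ activates exactly the middle and rare types.

\begin{proposition}\label{prop:middle}
$\Mid\ge T+\Um/k-5\lambda^{12}T-3KD$.
\end{proposition}

\begin{proof}
Let $N$ be the active set, and let $F=\bspn(N)\supseteq W$. Run the optimal policy on the same values. Since $\bt(A)=\rho(N)\ge\bt(N\cap\bar I)$,
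\[
\E\,\bt(N\setminus A)\le\E\,\bt(N\setminus I)+\E\,\bt(I\setminus\bar I)\le2D .
\]
Here we used \eqref{eq:delta} and the bound $\bt_i\le2(v_i-t_i)/\varepsilon$ on $N$. The expected surplus of the middle types in $W$ equals the expected sum of $v_i-t_i$ over the middle types in $N\setminus A$, so it is at most $2KD$. By \eqref{eq:greedy} and \eqref{eq:surplus},
\begin{equation}\label{eq:xi}
\Mid\ge T+\xi-3\varepsilon T-3KD,\qquad\text{where }\ \xi=\E\Big[\rho(F)-\sum_{j\in F}u_j\Big].
\end{equation}

To bound $\xi$, draw an independent set of $\bM$ with marginals $u/\bt$, independently of $N$. Let $J_m$ and $J_r$ be its middle and rare parts. Submodularity gives $\rho(N\mid J_r)\le\rho(F)-\bt(J_r\cap F)$, which has expectation $\xi$.

Let $N_1,\dots,N_k$ be independent copies of $N$, and let $N^{(a)}=N_1\cup\dots\cup N_a$. Then
\[
\rho(J_m\mid N^{(k)})\ge\rho(J_m\mid J_r\cup N^{(k)})\ge\bt(J_m)-\sum_{a=1}^k\rho(N_a\mid J_r).
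\]
So the left side has expectation at least $\Um-k\xi$. On the other hand,
\[
\E\,\rho(J_m\mid N^{(k)})\le K\sum_{i\text{ middle}}p_i\bt_i\,\P[i\notin\bspn(N^{(k)})]
\le K\,\E\,\rho(N_k\mid N^{(k-1)})\le\frac{2KT}{k}.
\]
For the second inequality, the sum is at most the expected weight of those $i\in N_k$ that are not spanned by $N^{(k-1)}\cup(N_k-i)$. For the third, the expected increments of $\rho(N^{(a)})$ are nonincreasing and sum to at most $2T$.

Therefore $\xi\ge\Um/k-2KT/k^2$. Substitute this into \eqref{eq:xi}.
\end{proof}

\paragraph{Few Partners}
For $x\in\X$, the policy $\Thin(x)$ activates every realized rare type. It activates a realized ordinary type $f$ with probability $\beta x_f/(2p_f)$.

\begin{proposition}\label{prop:thin}
$\Thin(x)\ge\Ur+\frac\beta4\,(\bt-w(x))\cdot x-O(\lambda^4)T$.
\end{proposition}

\begin{proof}
We may generate the active set by drawing $S$ as in Section~\ref{sec:lp} and then keeping each ordinary member with probability $1/2$. Let $V$ be the set of ordinary $f\in S$ with $f\notin\bspn(S-f)$, and let $S_0=S\setminus V$. Then $V$ is independent in $\bM/S_0$. By \eqref{eq:span}, \eqref{eq:rare} and \eqref{eq:small},
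\[
\E\,\bt(S_0)\le2T/K+\beta\,\E\,\bt(S)=O(\lambda^4)T,\qquad
\E\,\bt(V)\ge\beta\,\bt\cdot x-O(\lambda^4)T .
\]

Condition on $S$. Every kept member of $V$ is accepted, so $\E\,\bt(A)\ge\bt(V)/2$.

For rare $j\in\bspn(S)\setminus\bspn(S_0)$, let $V_j$ be the unique minimal subset of $V$ that spans $j$ in $\bM/S_0$. If $j\in W$, then all members of $V_j$ are kept and precede $j$. This has probability at most $1/4$, unless $V_j=\{f\}$ with $f\prec j$, when it has probability $1/2$. Let $\omega_f$ be the surplus of the exceptional types $j$ with $V_j=\{f\}$. The expected rare surplus in $W$ is then at most
\[
\tfrac34u(\bspn(S_0))+\tfrac14u(\bspn(S))+\tfrac14\omega(V)\le\bt(S_0)+\tfrac14\bt(V)+\tfrac14\omega(V).
\]
With \eqref{eq:greedy} this gives
\begin{equation}\label{eq:thin}
\Thin(x)\ge\Ur+\tfrac\beta4\,\bt\cdot x-\tfrac14\E\,\omega(V)-O(\lambda^4)T .
\end{equation}

It remains to bound $\omega(V)$. Applying \eqref{eq:span} to $S_0\cup\{f\in V:\omega_f>\bt_f\}$ shows that $\sum_{f\in V}(\omega_f-\bt_f)^+\le\bt(S_0)$. Each type counted in $\omega_f$ lies in $C^0_{S-f}(f)$, because $f$ is not a loop of $\bM/(S-f)$.

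Conditioned on $f\in S$, the set $S-f$ is distributed as a fresh copy of $S$ with the contribution of $e(f)$ deleted. That contribution is nonempty with probability at most $\beta+2/K\le2\beta$. Hence
\[
\E\,\omega(V)\le\beta\,\E\sum_fx_f\min\{u(C_S^0(f)),\bt_f\}+O(\lambda^4)T .
\]
If $f$ is not heavy, the minimum is at most $w_f$. For the heavy types, let $Z$ be a basis of them in $\bM/S$. The sets $C^0_S(f)$ for $f\in Z$ are disjoint, so \eqref{eq:span} gives $2\bt(Z)\le\bt(S)+\bt(Z)$. A second use of \eqref{eq:span} gives
\[
\sum_{f\text{ heavy}}x_f\bt_f\le\bt(S\cup Z)\le2\bt(S).
\]
Thus $\E\,\omega(V)\le\beta\,w(x)\cdot x+O(\lambda^4)T$ by \eqref{eq:small}. Substitute this into \eqref{eq:thin}.
\end{proof}

\section{Reserving Room for Partners}\label{sec:reserve}

When $x$ has many partners, we want to accept both an ordinary type and its partner. We work in $M$ itself and protect future pairs with two kinds of tokens. The sample $G$ stands for pairs whose first member has not yet arrived. Heavier tokens stand for the partners of types already accepted.

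\paragraph{The Policy}
The policy $\Res(x)$ first draws $S$ from $x$. This fixes the partner sets and the distribution of $G$.

For each $f$, let $H_f$ consist of at most one token: for $j\in C(f)$, it is a token on $j$ of weight $v_j/5$ with probability $p_j$. These collections are independent of each other and of $G$. For an accepted set $A$, put
\[
C(A)=\bigcup_{f\in A}C(f),\qquad H(A)=\bigcup_{f\in A}H_f,\qquad Y(A)=G\cup H(A).
\]
The \emph{critical value} and the \emph{posted price} of a type $i$ are
\[
\tau_i(Y;A)=\int_0^\infty\one[i\in\spn(A\cup\bE_\theta\cup Y_\theta)]\,d\theta,\qquad
\pi_i(A)=\E\,\tau_i(Y(A);A).
\]
The expectation is over the tokens only. The price is infinite if $i\in\spn(A)$, and otherwise
\begin{equation}\label{eq:critical}
\tau_i(Y;A)=\Phi(Y;A)-\Phi(Y;A+i).
\end{equation}

Call $f$ \emph{open} at $A$ if $\pi_f(A)\le(1+\lambda)\bt_f$ and $C(f)\cap C(A)=\emptyset$. Otherwise call it \emph{closed}. With current accepted set $A$, the policy acts as follows.
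\begin{itemize}
\item A realized rare type $j$ is accepted if $\pi_j(A)\le v_j/2$.
\item A realized ordinary type $f$ is accepted with probability $\alpha x_f/p_f$ if it is open.
\item Everything else is rejected.
\end{itemize}
The accepted set is independent in $M$. Prices never decrease during a run, and closed types stay closed.

\begin{proposition}\label{prop:reserve}
$\Res(x)\ge\Ur+\frac{\alpha}{220}\,(w(x)-2h(x))\cdot x-O(\lambda^3)T$.
\end{proposition}

We need two lemmas. The first bounds the total price of a suitable set.

\begin{lemma}\label{lem:balance}
Let $J$ be a collection of tokens such that, for every $\theta$, the tokens of weight at most $\theta$ are independent in $M/(A\cup\bE_\theta)$. Then for every $Y$,
\[
\sum_{(i,a)\in J}(\tau_i(Y;A)-a)^+\le R(Y;A),
\]
where $(i,a)$ denotes a token on $i$ of weight $a$.
\end{lemma}

\begin{proof}
The left side is the integral over $\theta$ of the number of tokens in $J$ that have weight at most $\theta$ and lie in $\spn(A\cup\bE_\theta\cup Y_\theta)$. This number is at most $r(Y_\theta\mid A\cup\bE_\theta)$.
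\end{proof}

The second lemma bounds the damage done by $A$ in terms of its \emph{cost} $c(A)=\bar T-\Phi(\emptyset;A)$.

\begin{lemma}\label{lem:prune}
Let $J$ be independent in $\bM$, and let $A$ and $S'$ be sets of types. There is $J'\subseteq J$ with $\bt(J\setminus J')\le c(A)+\bt(S')$ such that each $J'\cap B_\ell$ is independent in $M/(A\cup B_{>\ell}\cup(S'\cap B_\ell))$. With weights $\bt$, the set $J'$ satisfies the hypothesis of Lemma~\ref{lem:balance}.
\end{lemma}

\begin{proof}
In each band take a maximal such subset. By submodularity, a contraction lowers the rank of $J\cap B_\ell$ by no more than it lowers the rank of $B_\ell$. So the number of types lost in the band is at most
\[
r(B_\ell\mid B_{>\ell})-r(B_\ell\mid A\cup B_{>\ell})+|S'\cap B_\ell|.
\]
Weighted by $\bt$, these bounds sum to $c(A)+\bt(S')$. The last claim holds because each band of $J'$ is independent over $A$ and all higher bands.
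\end{proof}

\begin{proof}[Proof of Proposition~\ref{prop:reserve}]
Fix $S$, and put $\Omega=\alpha\,w(S)\cdot x\le6\alpha T$. Let $A$ be the final accepted set, and let $A_i$ be the accepted set just before $e(i)$ arrives.

If $f$ is accepted at a set $A'$, the new collection $H_f$ adds
\[
\gamma_f(A')=\E\,R(H_f\mid Y(A');A'+f)
\]
to the expected value of $\Phi$. In this definition $H_f$ is drawn independently of $Y(A')$. The quantity $\gamma_f$ is at most $w_f/5$, and it never increases during a run.

Write $R_A=\E[R(Y(A);A)\mid A]$, and define
\[
R_0=\E\,R(G),\qquad R_G=\E\,R(G;A),\qquad R_n=\E\,R_A,\qquad\Gamma=\E\sum_{f\in A}\gamma_f(A_f).
\]
The tokens are independent of the run throughout. We split the value of the policy into \emph{revenue}, the sum of the posted prices of the accepted types, and \emph{utility}, the remainder.

\medskip\noindent\emph{Step 1: Revenue.}
Telescoping \eqref{eq:critical} shows that the expected revenue is $\E\,c(A)+R_0+\Gamma-R_n$. Since $\tau_i(Y(A_i);A_i)\ge\tau_i(G;A_i)$, telescoping with $G$ alone shows that it is at least $\E\,c(A)+R_0-R_G$. Hence
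\begin{equation}\label{eq:revenue}
R_0+\Gamma-R_n\ge R_0-R_G\ge0 .
\end{equation}
In particular, $R_n\le R_0+\Gamma\le\Omega/50+\Omega/5=O(\alpha)T$.

\medskip\noindent\emph{Step 2: The cost is small.}
By \eqref{eq:critical}, $c(A)=\sum_{i\in A}\tau_i(\emptyset;A_i)$, and each term is at most the posted price. So ordinary types contribute $O(\alpha)T$ in expectation.

Call a rare type $j\in B_\ell$ \emph{displaced} if $j\in\spn(A_j\cup B_{>\ell})$. An accepted rare type contributes $\bt_j$ if it is not displaced, and at most $v_j/2$ if it is. Apply Lemma~\ref{lem:prune} with $S'=\emptyset$ to a random $J$ with marginals $u/\bt$. No displaced type is in $J'$, so the displaced types have total surplus at most $c(A)$. By \eqref{eq:rare},
\[
\E\,c(A)\le O(\alpha)T+2T/K+\tfrac34\E\,c(A).
\]
Therefore $\E\,c(A)=O(\alpha)T$.

\medskip\noindent\emph{Step 3: Utility.}
An accepted ordinary type has utility at least $-(\lambda+2\varepsilon)\bt_f$. In total these types have expected utility at least $-O(\lambda^3)T$.

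The value of $e(j)$ is independent of $A_j$, and prices never decrease. So the expected utility of the rare types is at least
\begin{equation}\label{eq:utility}
\E\sum_jp_j\,(v_j-2\pi_j(A))^+ .
\end{equation}
Fix $A$. We bound separately the terms outside and inside $C(A)$.

For the terms outside $C(A)$, draw an independent set $J$ of $\bM$ that consists of rare types and has marginals $u_j/\bt_j$. Apply Lemma~\ref{lem:prune} with $S'=S$. By the definition of partners, $J'\cap C(A)=\emptyset$. Using \eqref{eq:rare} and Lemma~\ref{lem:balance}, these terms sum to at least
\begin{align*}
\E_J\sum_{j\in J'}\frac{p_j\bt_j}{u_j}\,(v_j-2\pi_j(A))
&\ge\E_J\Big[\bt(J')-\frac4K\sum_{j\in J'}\pi_j(A)\Big]\\
&\ge\Ur-c(A)-\bt(S)-\frac4K(2T+R_A).
\end{align*}

For the terms inside $C(A)$, draw $H(A)$ and compute $\Phi(H(A);A)$ by the greedy algorithm. Let $J$ now be the chosen tokens of $H(A)$. Their total weight $v(J)/5$ is at least $R(H(A);A)$, and by the greedy rule they satisfy the hypothesis of Lemma~\ref{lem:balance}. Accepted types have disjoint partner sets, so $j$ occurs in $J$ with probability at most $p_j$. These terms therefore sum to at least
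\[
\E_J\sum_{j\in J}(v_j-2\pi_j(A))\ge\tfrac35\,\E_J\,v(J)-2R_A\ge3\,\E[R(H(A);A)\mid A]-2R_A .
\]
Subadditivity gives $\E[R(H(A);A)\mid A]\ge R_A-R_0$. So the expected sum $U$ of the terms of \eqref{eq:utility} inside $C(A)$ satisfies $U\ge\max\{0,R_n-3R_0\}$.

Put $g=R_0+\Gamma-R_n+U$. When we add revenue and utility, the cost $c(A)$ cancels. With \eqref{eq:revenue} we obtain
\begin{equation}\label{eq:gain}
\E\,v(A)\ge\Ur+g-\bt(S)-O(\lambda^3)T,\qquad g\ge R_0-R_G,\qquad g\ge\Gamma-2R_0 .
\end{equation}

\medskip\noindent\emph{Step 4: Few types are closed.}
Apply Lemma~\ref{lem:prune} with $S'=\emptyset$ to a random $J$ with marginals $x$. By Lemma~\ref{lem:balance}, the types in $J'$ with $\pi_f(A)>(1+\lambda)\bt_f$ have $\bt$-weight at most $R_A/\lambda$.

If instead $C(f)\cap C(A)\ne\emptyset$, then $f$ is spanned in $\bM$ by $S$ and the ordinary members of $A$. Those members have expected $\bt$-weight at most $2\alpha T$. So \eqref{eq:span} and Steps 1 and 2 give
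\[
\E\sum_{f\text{ closed at }A}x_f\bt_f\le\E\,c(A)+R_n/\lambda+\bt(S)+2\alpha T\le\bt(S)+O(\lambda)T .
\]
Consequently
\begin{equation}\label{eq:closed}
\Omega':=\alpha\,\E\sum_{f\text{ closed at }A}x_fw_f\le3\alpha\,\bt(S)+O(\lambda^3)T .
\end{equation}

\medskip\noindent\emph{Step 5: Bounding the gain.}
A type that is open at $A$ was open at $A_f$, and $\gamma_f(A_f)\ge\gamma_f(A)$. Hence
\[
\Gamma=\sum_f\alpha x_f\,\E\big[\one[f\text{ open at }A_f]\,\gamma_f(A_f)\big]\ge\E\sum_{f\text{ open at }A}\alpha x_f\gamma_f(A).
\]

Let $\hat G$ be an independent copy of $G$ with all weights multiplied by $20$. Its tokens have weights $v_j/5$, and $\E\,R(\hat G;A)\ge20R_G$. By submodularity, $R(\hat G;A)$ is at most $R(Y(A);A)$ plus the sum of the marginal values of its pairs over $Y(A)$. The marginal value of a pair on $f$ and $j$ is at most
\[
v_j/5+R\big(\{(j,v_j/5)\}\mid Y(A);A+f\big).
\]
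This pair occurs with probability $\alpha x_fp_j$. Taking expectations, and separating open from closed types,
\[
20R_G\le R_n+\Omega/5+\Gamma+\Omega'/5 .
\]
Multiply by $5$ and use $R_n\le R_0+\Gamma$. Then substitute $R_G\ge R_0-g$ and $\Gamma\le g+2R_0$ from \eqref{eq:gain}. The result is
\begin{equation}\label{eq:g}
110\,g\ge75R_0-\Omega-\Omega'.
\end{equation}

The LP coefficients enter through $R_0$. By submodularity, $R(G)$ is at least the sum of the marginal values of its pairs, each taken over the other pairs of $G$. Elements contribute to $G$ independently, and a marginal value only falls when a further pair is added. Therefore
\[
100R_0\ge\alpha\sum_fx_f\sum_{j\in C(f)}p_j\cdot100\,\E\,R([f,j]\mid G)=2\Omega-\alpha\,\E_G[h(S,G)]\cdot x .
\]
Since $h\ge0$, inequality \eqref{eq:g} now gives
\[
110\,g\ge\Omega/2-\alpha\,\E_G[h(S,G)]\cdot x-\Omega'.
\]
Insert this and \eqref{eq:closed} into \eqref{eq:gain}, and average over $S$ using \eqref{eq:small}.
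\end{proof}

\section{Beating One Half}\label{sec:main}

All our bounds are linear, so a fixed mixture of the four policies suffices.

\begin{theorem}\label{thm:main}
There is an absolute constant $\delta>0$ and a randomized polynomial-time policy that earns at least $(1/2+\delta)\Opt$ on every instance.
\end{theorem}

\begin{proof}
Let $\Lambda=4/\beta+220/\alpha\le5\lambda^{-3}$. The policy $\Mix$ samples $x$ by Proposition~\ref{prop:solve}. It runs $\Thin(x)$ with probability $4/(\beta\Lambda)$, and $\Res(x)$ otherwise. In Propositions~\ref{prop:thin} and~\ref{prop:reserve} the terms in $w(x)$ then cancel, so
\[
\Lambda\,(\Mix-\Ur)\ge\E[(\bt-2h(x))\cdot x]-O(\lambda)T\ge T/2-O(D)
\]
for small $\lambda$. By \eqref{eq:surplus} and $\Delta\le D$,
\[
\Mix\ge T-\Um+\lambda^3T/10-\varepsilon T-O(D).
\]
Adding $k$ times Proposition~\ref{prop:middle} cancels $\Um$:
\[
\frac{k\cdot\Mid+\Mix}{k+1}\ge T+\frac{\lambda^3/10-5\lambda^4-\varepsilon}{k+1}\,T-O(K)D\ge T+\lambda^{12}T-O(K)D .
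\]
Now average over the shift. By Lemma~\ref{lem:shift}, the last term becomes $O(\lambda^{-16})\Delta$, which is at most $\lambda^{-17}\Delta/2$ for small $\lambda$.

Run this mixture with probability $\lambda^{17}$, and run $\Base$ otherwise. Since $\Base\ge T$ and $\Opt=2T-\Delta\le2T$, the expected value is at least
\[
T+\lambda^{29}T-\frac\Delta2=\frac{\Opt}2+\lambda^{29}T\ge\Big(\frac12+\frac{\lambda^{29}}2\Big)\Opt .
\]
Appendix~\ref{apx:time} implements the policy in polynomial time with an additional loss of $O(\lambda^{30})T$. As $T\le\Opt$, we may take $\delta=\lambda^{29}/4$.
\end{proof}

\section{Discussion and Future Work}

The ratio $1/2$ is optimal against the prophet, but it is not the limit of efficient computation against the best online policy. The benchmark's ignorance of the future is used only in the product $x_fp_j$ of Proposition~\ref{prop:valid}.

The main open question is the best achievable ratio. Our argument is perturbative, and a substantial constant will probably need a direct rounding of a stronger LP. Our policy also uses the arrival order to define partners. We do not know whether $1/2$ can be beaten in every matroid when the order is known only to the benchmark.

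\appendix

\section{Running Time in the Proof of Theorem~\ref{thm:main}}\label{apx:time}

We use two standard facts~\cite{Fuj}. Given a value oracle for a rational submodular function, one can compute its maximal minimizer in polynomial time. Given the rank oracle of a polymatroid, one can compute Euclidean projections onto it in polynomial time.

\paragraph{Preprocessing}
In Lemma~\ref{lem:prices}, submodular minimization tests whether some nonempty $X$ has $U_X(\theta)\ge\theta r(X)$. Testing the support values locates the largest such $\theta$ in an interval on which every $U_X$ is affine, say $U_X(\theta)=a(X)-\theta a'(X)$. There the price is
\[
\max_{X\neq\emptyset}\frac{a(X)}{r(X)+a'(X)}.
\]
This is a rational of polynomial size, so binary search and rational reconstruction find it exactly. The rank function of $\X$ is also evaluated by submodular minimization. The coefficients $h(S,G)$ are computed by the greedy algorithm.

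\paragraph{Estimating the Posted Prices}
Suppose $i\notin\spn(A)$. List the polynomially many possible tokens, including the base tokens, in a fixed order of decreasing weight. The critical value of $i$ is the weight of the first present token at which $i$ becomes spanned. Calling that token \emph{critical}, we have
\[
\pi_i(A)=\sum_{\text{tokens }o}\operatorname{weight}(o)\cdot\P[o\text{ present}]\cdot\P[o\text{ critical}\mid o\text{ present}].
\]
The product of the first two factors is known and is at most $2T$. The conditional distribution in the third factor is easy to sample.

Let $\zeta=\lambda^4T/n$. By Hoeffding's inequality, polynomially many fresh samples give an estimate in $[\pi_i(A)-\zeta,\pi_i(A)]$ with probability at least $1-\lambda^{30}/n$.

Suppose first that the estimates always lie in this range. Then every price test that holds for the true price also holds for the estimate. Conversely, the true price of an accepted type exceeds its threshold by at most $\zeta$. We keep the true prices in the proof of Proposition~\ref{prop:reserve}. The bounds in Steps 2 and 3 change by $O(n\zeta)=O(\lambda^4)T$, and the first equality in Step 5 becomes ``$\ge$''. The proposition is therefore unchanged.

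\paragraph{Sampling Errors}
Whatever the values are, some estimate fails with probability at most $\lambda^{30}$. The shift matters only through the partition into bands. This partition and all other random choices can be sampled with polynomially many bits, to total variation distance $\lambda^{30}$ overall.

Every independent set of realized types has value at most $T+\sum_{i\text{ realized}}(v_i-t_i)^+$, and this bound has expectation $2T$. So these errors cost $O(\lambda^{30})T$ in total.

\end{document}
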